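\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\e}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cone}{\mathsf C}

\begin{document}

\title{Stably hyperbolic Reeb flows that are not Anosov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an Anosov contact form on a closed $3$-manifold, we construct a $C^1$-close smooth contact form with a $C^r$ neighborhood, for some finite $r$, in which every Reeb orbit is hyperbolic and no Reeb flow is Anosov. We also construct an open set of area-preserving diffeomorphisms of the torus that are not Anosov and have only hyperbolic periodic points. Thus Newhouse's dichotomy between uniform hyperbolicity and elliptic orbits fails in the $C^\infty$ topology. The examples come from a map whose renormalization reproduces it and corrects perturbations.
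\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we answer the following question about Reeb flows in dimension three: if every smooth contact form near $\lambda$ has only hyperbolic Reeb orbits, must the Reeb flow of $\lambda$ be Anosov? The answer is no. The same construction disproves the corresponding conjecture for area-preserving surface diffeomorphisms.

Section~\ref{sec:back} fixes conventions. Sections~\ref{sec:chan} to~\ref{sec:arr} develop four tools, which we combine in Section~\ref{sec:self}. In Section~\ref{sec:trap}, we prove the main result. The rest of this section discusses earlier work and outlines the construction, ending with the statement of Theorem~\ref{thm:main}.

\subsection{Elliptic orbits and weak stability}

Embedded contact homology (ECH) is much simpler in the absence of elliptic orbits. Colin-Ghiggini-Honda \cite{CGH} and Bao-Honda \cite{BH} remove the elliptic orbits below any given action by a $C^1$-small change of the contact form, and Rooney \cite{R} uses such forms to define ECH cobordism maps by counting curves. It is natural to ask when elliptic orbits are absent at every action level, and remain absent after perturbation.

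A contact form or an area-preserving diffeomorphism is \textbf{$C^r$ weakly stable} if all periodic orbits of all its $C^r$-close neighbors are hyperbolic. Anosov systems are weakly stable. Newhouse \cite{N} proved the converse for surface diffeomorphisms when $r=1$. Versions for flows, with perturbations that are $C^1$-small on the vector field, appear in \cite{BFR,CM}. The converse is conjectured for every $r\le\infty$; see Berger-Turaev \cite[Section 1.7]{BT}, who record it as open for all $r\ge2$. The smooth closing lemmas obtained from ECH by Irie \cite{I} and Asaoka-Irie \cite{AI} supply one ingredient of Newhouse's proof in the $C^\infty$ topology. In the other direction, Shibata \cite{Sh} and Wang \cite{W} recently found convex hypersurfaces with only hyperbolic orbits. Those are individual examples of class $C^2$.

\subsection{Renormalization}

We start with a map $F$ that has two affine branches, a saddle and a homoclinic return. In Section~\ref{sec:chan}, we modify $F$ so that a tiny box drifts rigidly along a long \emph{channel} and then returns by a rescaled copy of $F$. Orbits that avoid the box stay hyperbolic. The slowing down is in the spirit of Katok \cite{K}.

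At each site of the channel we then apply to the box one of finitely many maps, called \emph{letters}. The whole modification has the form $G=F\circ M$, and its return map is $F$ composed with the word formed by the letters. Spreading a prescribed map along an orbit in this way goes back to Ruelle-Takens \cite{RT} and Turaev \cite{T}. We choose the word so that its product is extremely close to $M$ itself. This is possible because the word can read its own description, as in von Neumann's self-reproducing automata \cite{vN} and the self-simulating systems of G\'acs \cite{G} and Durand-Romashchenko-Shen \cite{DRS}.

\subsection{Error correction}

Renormalization usually magnifies perturbations, and the main task is to make it contract them. We use two mechanisms, each of which removes the errors that the other lets through.

In Section~\ref{sec:words}, we build words that are insensitive to errors which depend only on the letter and affinely on its position. The idea resembles dynamically corrected gates in quantum control \cite{KV}. In Section~\ref{sec:clus}, we arrange several passages of the box in a tight \emph{cluster}, over which any smooth error sums to nearly zero. The word that produces $M$ has to distinguish individual sites, and errors made while doing so vary arbitrarily from site to site. We perform those steps only while the clusters are intact (Section~\ref{sec:arr}). The steps that break the clusters treat all sites of a given type alike, so their errors are of the first kind.

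\subsection{The main theorem}

\begin{thm}\label{thm:main}
There is an integer $r_0$ such that the following hold.
\begin{enumerate}
\item Let $\lambda$ be a contact form with Anosov Reeb flow on a closed $3$-manifold. Arbitrarily $C^1$-close to $\lambda$, there is a smooth contact form with a $C^{r_0}$ neighborhood in which every Reeb orbit is hyperbolic and no Reeb flow is Anosov.
\item There is a smooth area-preserving diffeomorphism of $T^2$ with a $C^{r_0}$ neighborhood, among area-preserving diffeomorphisms, in which every periodic point is hyperbolic and no map is Anosov.
\end{enumerate}
In particular, weak stability does not imply uniform hyperbolicity for any $r_0\le r\le\infty$.
\end{thm}

We do not estimate $r_0$. We also do not decide whether weakly stable systems exist on manifolds, such as $S^3$, that carry no Anosov system.

\section{Background}\label{sec:back}

In this section, we fix notation and describe the class of maps that we renormalize.

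\subsection{Conventions}

We write $z=(x,y)$, identify a Hamiltonian $H$ with the vector field $(-H_y,H_x)$, and denote its time-one map by $e^H$. The vertical shear $(x,y+f(x))$ and the horizontal shear $(x+f(y),y)$ have \textbf{coefficient} $f'$. Let $E=x\partial_x+y\partial_y$. If $T$ preserves area and $\psi$ has constant divergence, then $\partial_T\psi=T^*\psi-\psi$ is Hamiltonian. If $H$ is homogeneous of degree $d$, then
\begin{equation}\label{eq:euler}
\partial_{e^{tH}}E=(2-d)tH.
\end{equation}

All objects depend on a parameter $\e\to0$, with $1/\e\in\Z$. Implied constants may depend on every choice except $\e$. A map has \textbf{frequency} $\nu$ if its derivatives of order $j\ge1$ are $O(\nu^j)$, up to any order prescribed in advance. It is \textbf{bounded} if it has frequency $1$. We also use these terms \textbf{in units} $s$, meaning in the coordinate $z/s$, and \textbf{in the frame} $s\times s'$, meaning in the coordinates $(x/s,y/s')$.

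We write $\approx$ for equality up to $O(\e^A)$ in $C^A$, where the accuracy $A$ can be prescribed. We freely absorb losses by fixed powers of $\e$ into $\approx$.

The parameters are chosen in the following order:
\[
\rho,\quad L,\quad m;\qquad r;\qquad \zeta\asymp\e^{\gamma};\qquad b\asymp\zeta^{-\gamma'};\qquad A.
\]
Here $1/\rho$, $L$ and $m$ are large powers of $1/\e$, which we may round by a factor of at most $1/\e$, and $r$ and $b$ are integers. The letter $C$ denotes an exponent. It is absolute unless we say otherwise, and it never depends on $r,\gamma,\gamma'$ or $A$. We take $\gamma,\gamma'>0$ so small that
\begin{equation}\label{eq:small}
\zeta^{-Cr}\le1/\e,\qquad b^C\le\zeta^{-1/2}
\end{equation}
for all the exponents that occur.

\subsection{Splitting}

\begin{lemma}\label{lem:split}
Let $\nu$ be a positive power of $1/\e$. Let $H_t=\sum_{i=1}^Nc_i(t)H_i$ with $N=O(\nu)$. Suppose that the $c_i$ and the vector fields $H_i$ have size $O(\nu)$ and frequency $\nu$, and that the flow of $H_t$ has frequency $\nu$. Then its time-one map is $\approx$ a product of $O(\nu^C)$ short flows of the $H_i$. The partial products have frequency $\nu^C$.
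\end{lemma}

\begin{proof}
For each $k$, Suzuki's formula \cite{Su} is a product of flows of the $H_i$ that agrees with the flow of the sum to order $k$ in the time step. It consists of a number of monotone sweeps through the indices that depends only on $k$. Time dependence is included by treating $t$ as a coordinate. With $\nu^C$ equal steps, the total error in $C^j$ is $O(\nu^{C(j+1)-k})$. Take $k$ large. A partial product is $\approx$ the flow followed by part of one step.
\end{proof}

Similarly, high-order difference quotients give $\{H,K\}\approx t^{-1}\sum_kc_k\,K\circ e^{ktH}$, with boundedly many terms, when the vector fields have size and frequency $\nu$ and $t=\nu^{-C}$. The flow of each term is a conjugate of the flow of $K$.

\subsection{Systems}

Let $\Pi$ be a large power of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $\mu>1$ be the large eigenvalue of $\Lambda=\Pi^2$. Write $\mathbf e=(1,0)=h-h'$, where $h\simeq(0.72,0.45)$ is unstable and $h'\simeq(-0.28,0.45)$ is stable. Set
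\[
D_0=\{\alpha h+\beta h' : -0.1\le\mu\alpha,\mu\beta\le1.1\},\qquad
D_1=h+\{\alpha h+\beta h' : |\mu\alpha|,|\mu\beta|\le0.1\}.
\]
Define $F$ on $D=D_0\sqcup D_1$ by $F(z)=\Lambda z$ on $D_0$ and $F(z)=\Lambda(z-\mathbf e)$ on $D_1$. Then $F$ is injective, and $h$ is homoclinic to $0$. The closure of its orbit lies in the interior of $D\cap F(D)$, and $-0.1<x<0.81$ on $D\cup F(D)$.

Let $\Cone_\alpha$ be the double cone $\{xy\ge0\}$, widened by the angle $\alpha$ on each side. A matrix is \textbf{strict} if it maps $\Cone_{1/10}$ into $\Cone_{-1/10}$. Matrices near $\Pi$ or $\Lambda$ are strict.

\begin{defn}
A \textbf{system} is an area-preserving embedding $S$ of a neighborhood of $D$ into the plane. A finite orbit in $D$ is \textbf{maximal} if it starts outside $S(D)$ and its last step leaves $D$. We say that $S$ is \textbf{$n$-sound} if its periodic orbits of length at most $n$ are hyperbolic, and its derivative along every maximal orbit of length at most $n$ is strict.
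\end{defn}

\section{Channels}\label{sec:chan}

In this section, we modify $F$ so that it induces a copy of itself on a small box.

\subsection{Plateaus and ramps}

Let $P$ be a product of at least six linear shears with positive coefficients, alternately horizontal and vertical. For example, $P=\Pi$. Choose an odd nondecreasing function $f$ that vanishes near $0$, equals $x$ for $|x|\ge1$, and satisfies $|f|=O(f')$ on $[-1,1]$. Replace each factor $(x,y+cx)$ by $(x,y+cf(x))$. The correction has a Hamiltonian supported in the strip $|x|\le1$, which we cut off slowly at a large value of $|y|$. Treat the horizontal factors in the same way.

The result is the \textbf{plateau map} of $P$. It equals $P$ outside a compact set and the identity near $0$. A distant point lies in the strip of at most one factor. So the derivative at each point is either a product of shears with nonnegative coefficients, or a matrix with uniformly positive entries. A plateau \emph{of size $\sigma$} is a rescaled copy in which the modification and its image lie within distance $\sigma$ of the center.

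Next, let $B$ be convex, with $B(u)=0$ for $u\le-1$ and $B(u)=u$ for $u\ge1$. We take $B$ quadratic near $0$, with $B'(0)=1/2$ and $B'=O(B'')$ for $u\le0$. A \textbf{ramp} of width $s\le1$ is the time-one map of
\[
H=c\,s\,B\bigl(\pm(x-x_0)/s\bigr)\,\chi(z/R),
\]
where $0\le c\le2$, $|x_0|\le1$, $\chi$ is a cutoff, and $R$ is a large absolute constant. Away from the cutoff zone, it is a vertical shear with nonnegative coefficient.

At every point, its derivative maps $\Cone_0$ into $\Cone_{O(1/R)}$. Indeed, $D^2H\ge-O(1/R)$, so no direction turns clockwise by more than $O(1/R)$. It remains to follow the vertical direction. We have $D^2H=O(1/R)$ unless $|x-x_0|\le s$. A trajectory that meets this strip stays in $|x-x_0|\le2s$, where $H_{xx}=O(1/s)$, $H_{xy}=O(1/R)$ and $H_{yy}=O(s/R)$. In the frame $s\times1$, the vertical vector therefore changes by $O(1/R)$.

We fix $\mu\gg R$.

\subsection{Construction}

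A channel has parameters $w\ll\ell\ll\sigma\ll\delta\ll1$ and an integer $m\ge2$ with $mw\ll\delta$. Here $\ll$ requires only a large constant ratio. Let $j(x,y)=(wx,\,wx+\ell y)$.

Divide each step of $F$ into two half-steps with derivative $\Pi$, and call the points between them \emph{middle points}. There is an orbit segment of $F$, the \textbf{chord}, that passes once through $D_1$ and runs between the middle points
\[
p_+=(mw,\,mw+\delta_+)\quad\text{and}\quad p_-=(-w,\,-w+\delta_-).
\]
Indeed, this amounts to two linear equations for $\delta_\pm$. Since $(0,1)\simeq0.62h+1.62h'$, they have a solution in $[\delta/2,2\delta]$ for $\delta$ in a geometric sequence. The other middle points of the chord are at distance at least $\mu\delta/10$ from the origin.

We modify $F$ in three ways.
\begin{enumerate}
\item Near each point of the chord, replace the half-step by a plateau of size $\sigma$, so that it becomes a translation nearby. At the origin, replace both half-steps by plateaus of size $\delta/100$.
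\item Between the half-steps, insert near the origin the translation by $(w,w)$, followed by two ramps. One lowers $\{x\le0.82w\}$ by $\delta_-$ and fixes $\{x\ge0.88w\}$. The other raises $\{x\ge(m-0.4)w\}$ by $\delta_+$ and fixes $\{x\le(m-0.6)w\}$. All three maps are cut off at scale $R\delta$.
\item At the middle point after $p_+$, insert a map that equals $j\Lambda j^{-1}$, centered at that point, on the image under $j$ of the unit disk. To do so, write $j\Lambda j^{-1}$ as a vertical shear with positive coefficient $\asymp\ell/w$ between two horizontal shears with positive coefficients $\asymp w/\ell$. Realize the vertical one by a ramp, a small translation, and a linear shear with coefficient $w/\ell$. Cut off all factors at scale $R\sigma$.
\end{enumerate}
We call the resulting system $W$ a \textbf{channel}.

The set $j(D_0)$ drifts by $(w,w)$ at each step and is lifted to $p_++j(D_0)$ at step $m$. The set $j(D_1)$ is lifted one step earlier, to $p_++j(D_1-\mathbf e)$. Both follow the chord and are lowered at its end. If $n_i$ is the return time, then
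\[
j^{-1}W^{n_i}j=F\quad\text{near }D_i .
\]
The disjoint sets $W^tj(D_i)$, for $0\le t<n_i$, are the \textbf{cells}, and those with a given $i$ form a \textbf{tube}. They are bounded in the frame $w\times\ell$, also at middle times. For a system $S$ that follows the tubes, the \textbf{induced system} is $j^{-1}S^{n_i}j$.

\subsection{Soundness}

\begin{lemma}\label{lem:sound}
Let $S=W\circ Q\circ e$, where $Q$ is supported in the interiors of the cells and $e$ is sufficiently $C^1$-close to the identity. If the induced system is $(n-1)$-sound, then $S$ is $n$-sound.

We may replace $j$ by a sufficiently close chart. We may also compose $W$ with a $C^1$-small map supported in the interior of $D\cap F(D)$, away from the modifications. If $w$, $\|DQ\|^{-1}$ and the distance from the support of $Q$ to the boundaries of the cells are bounded below by a power of $\e$, then ``sufficiently close'' can be taken to be a power of $\e$.
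\end{lemma}

\begin{proof}
If a step of $W$ meets a cutoff zone from (2) or (3), then both half-steps are linear there, and the step is strict. The derivative of any other step is a product of boundedly many uniformly positive matrices and shears with coefficients in $[0,O(1/w)]$.

Such a shear maps $\Cone_\alpha$ into $\Cone_{\alpha+O(\alpha^2/w)}$. If its coefficient is at least $cw$ and $\alpha\ll w$, it also moves one side of the cone into $\Cone_0$. Vertical and horizontal shears do this for opposite sides, and positive or strict matrices do it for both. We call this a \emph{reset} of that side.

We claim that, for small $c$, each side is reset once in every $O(1/w)$ steps of any $w^2$-pseudo-orbit. Consider a stretch with no reset of the first side. All its half-steps lie in the modified zones. It cannot traverse the whole chord, because of the linear shears in (3). So, apart from $O(\log(1/w))$ steps at its ends, it stays in the zone at the origin. There the conditions $|f|=O(f')$ and $B'=O(B'')$ show that the vertical shears move it by $O(cw)$. Hence $y$ increases by at least $w/2$ at each step, which bounds the length. For the other side, use $x$ in place of $y$.

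Now take a periodic or maximal orbit of $S$. Whenever it meets the support of $Q$, it is in the course of a full passage through a perturbed tube. If it is periodic and consists only of such passages, it is a shorter periodic orbit of the induced system, and so is hyperbolic.

Otherwise, each maximal string of consecutive passages is a shorter maximal orbit of the induced system. Its derivative maps $j\Cone_{1/10}\supset\Cone_{cw}$ into $j\Cone_{-1/10}\subset\Cone_0$, so it resets both sides. At all remaining steps, we may assume that $S$ is $w^{20}$-close to $W$ in $C^1$. The images of $\Cone_{w^{10}}$ along the orbit therefore stay in $\Cone_{2w^{10}}$, and eventually lie in $\Cone_{w^{11}}$. So a periodic orbit is hyperbolic. The first and last steps of a maximal orbit avoid all modifications and have derivative near $\Lambda$, so the total derivative is strict.
\end{proof}

\section{Words}\label{sec:words}

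In this section, we express maps supported in a small disk as words in a finite alphabet, in a way that is insensitive to errors in the letters.

\subsection{Letters and noise}

Fix a large disk $\DD$ about the origin.

\begin{defn}
A \textbf{row map} is the time-one map of a bounded Hamiltonian of mean zero, supported in $\DD$, that is a polynomial in $x$ alone or in $y$ alone on a fixed neighborhood of $0$. We call it vertical or horizontal accordingly, and we require that it move $0$ by $O(\e)$. A \textbf{letter} is a product of boundedly many row maps. An \textbf{alphabet} is a set of boundedly many letters that is closed under inverses.
\end{defn}

A word $T_0,T_1,\dots$ has partial products $H_k=T_{k-1}\cdots T_0$. It is \textbf{null} if its product is the identity. It is \textbf{short} if it has length $O(1/\e)$ and its partial products are letters. A \textbf{noise} is a sequence of vector fields $Y_k$, and its \textbf{response} is $\sum_kH_k^*Y_k$. This is the first variation of the product when each $T_k$ is replaced by $T_k\circ e^{Y_k}$. The response of $\partial_{T_k}\psi$ is $\partial_T\psi$, where $T$ is the product.

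Let $a,u,v$ be letters that equal $(2x,y/2)$, $(x,y+x)$ and $(-y,x)$ on the disk of radius $10$. Put $I=|z|^2/2$. We fix the following Hamiltonians of mean zero:
\begin{itemize}
\item $X_1=x\chi(|z|)$, where $\chi$ is supported in the unit disk and equals $1$ near $0$;
\item $X_4$, equal to $x^4$ near $0$;
\item the \textbf{twist} $U$, a radial function equal to $I^2/2$ on the unit disk.
\end{itemize}
Since $I^2$ is a combination of $x^4$, $y^4$ and $(x\pm y)^4$, we have $U=X_0+\sum c_iX_4\circ g_i$, where the $g_i$ are words in $u,v$ and $X_0$ vanishes near $0$.

The \textbf{standard letters} are $\id,a,u,v$, the maps $e^{\e^pX_d}$ for $d=0,1,4$ and $1\le p\le p_0$, and their inverses. Here $p_0$ depends on $A$. By writing times in base $1/\e$ and using one step of Suzuki's formula, we obtain short words $\approx e^{\pm\e^pU}$, which we call \textbf{twist words}. So small translations near $0$, and flows of $U$ for times up to $\e^{-C}$, are $\approx$ words of length $O(\e^{-C})$.

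An alphabet is \textbf{admissible} if it contains the standard letters and the germ at $0$ of each letter is that of a standard word of bounded length. The next lemma says that null words detect every noise other than a change of coordinates. We prove it in Appendix~\ref{sec:app}. Polynomial vector fields are measured in units $s\in[\e^{1/2},1]$.

\begin{lemma}\label{lem:rigid}
Every admissible alphabet $\mathcal A'$ lies in an admissible alphabet $\mathcal A$ that has boundedly many short null words with the following property. Let $(Y_T)_{T\in\mathcal A}$ be polynomial Hamiltonians of bounded degree, and let $R_i$ be the responses near $0$ of the null words. Then there is a polynomial field $\psi$ of constant divergence, linear in $Y$, such that
\[
|\psi|=O(\e^{-C}|Y|),\qquad |Y_T-\partial_T\psi|=O\bigl(\e^{-C}\max_i|R_i|\bigr)\quad\text{for }T\in\mathcal A'.
\]
\end{lemma}

\subsection{Compensation}

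\begin{lemma}\label{lem:comp}
Let $s=\e^{1/4}$ or $\e^{1/2}$, and consider boundedly many short words $T$ in $\mathcal A'$. There are words $\widehat T$ in $\mathcal A$, with the same products and a common length $l=O(\e^{-C})$, such that the following holds. Give each letter $T'$ the noise $Y_{T'}+\kappa E$, with $Y$ as in Lemma~\ref{lem:rigid} and $|Y|,|\kappa|\le1$. Then the response of $\widehat T$ is
\[
\approx\partial_T\psi+l\kappa E\qquad\text{on }|z|\le s\e^{1/8}.
\]
The partial products of $\widehat T$ have frequency $\e^{-C}$. On $|z|\le s$ they have size $O(s)$ and are bounded in units $s$.
\end{lemma}

\begin{proof}
We work in units $s$. Pad the null words with $\id$ to a common length $l_0$. Their responses are $R_i'+\kappa'E$, where $\kappa'=l_0\kappa$ and the $R'_i$ are polynomial Hamiltonians. Let $\mathcal V$ be the space of all tuples $((R'_i),\kappa')$ of the relevant degree. Let $\mathcal J$ be the space of jets at $0$ of Hamiltonian fields, of an order that is large compared to $A$. Consider the maps
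\[
\phi=c+g\circ\phi_0,\qquad \phi_0(z)=(z+c')\,e^{it|z+c'|^2},\qquad g\in SL_2(\Z).
\]
Each is $\approx$ a standard word of length $O(\e^{-C})$. Let $\mathsf m(\phi,i)\in\operatorname{Hom}(\mathcal V,\mathcal J)$ send a tuple to the jet of $\phi^*(R_i'+\kappa'E)-\kappa'E$.

\emph{Claim: every nonzero functional on $\operatorname{Hom}(\mathcal V,\mathcal J)$ is negative at some $\mathsf m(\phi,i)$, and is nonconstant along some smooth path of such elements.}

For a suitable $i$, the value of the functional is $\sum_\alpha\varphi_\alpha(\phi^*Z_\alpha-\frac12(\operatorname{div}Z_\alpha)E)$. Here the $Z_\alpha$ are independent homogeneous fields, and the $\varphi_\alpha\in\mathcal J^*$ are nonzero. Let $k$ be the largest degree of a $Z_\alpha$. The value is a polynomial in $c$, whose part of degree $k$ is
\[
\sum_{\deg Z_\alpha=k}\varphi_\alpha\bigl(\phi_0^*(g^{-1}Z_\alpha(c))\bigr).
\]
The pullback of a constant field has a component of $\phi_0$ as its Hamiltonian. The derivatives of $\phi_0$ in $t$ and $c'$ span all polynomials, and the matrices $g^{-1}$ span all matrices. So if this expression were independent of $\phi_0$ for all $c$ and $g$, then the $\varphi_\alpha$ in it would vanish. The expression is also odd in $g$. The claim follows, on taking $c$ large when $k>0$.

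We can therefore fix finitely many elements $\mathsf m(\phi,i)$ with $0$ in the interior of their convex hull. We can also fix paths $\mathsf m(\phi^\beta(t),i_\beta)$ whose derivatives at $t=0$ form a basis.

Precede $T$ by excursions $\phi^{-1}[\ ]\phi$, one for each of the chosen elements, and one for each of $\phi^\beta(0)$ and $\phi^\beta(\e^p)$ with $1\le p\le p_1$, where $p_1$ is large. The brackets will be filled with copies of the corresponding null words. Pad the words $T$ to a common length. By Lemma~\ref{lem:rigid}, the response of the unfilled word differs from the desired one by a linear function on $\mathcal V$ of norm $O(\e^{-C})$. Each inserted null word adds $\mathsf m(\phi,i)$ to this difference.

First put $\e^{-2}$ copies in each excursion of the second kind. Then distribute $\e^{-C}$ copies, for a larger $C$, among the excursions of the first kind. By the convex hull property, this reduces the difference to $O(1)$. Finally, for $p=1,\dots,p_1$, move $O(1/\e)$ copies between $\phi^\beta(0)$ and $\phi^\beta(\e^p)$. This reduces the difference from $O(\e^{p-1})$ to $O(\e^p)$. The total length does not depend on $T$. Taylor's theorem gives the estimate on the smaller disk.
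\end{proof}

\subsection{Programs}

The \textbf{core} is the disk $|z|\le\e$, and \emph{core units} are units $\e$. An \textbf{operation} of frequency $\nu\ge b$ is the time-one map of a time-dependent Hamiltonian of mean zero, supported in the core, such that the Hamiltonian and its flow have frequency $\nu$ in core units.

A \textbf{program} is a sequence of $O(\zeta^{-C})$ operations of frequency $\zeta^{-C}$, some of which are marked \textbf{fragile}. It may also contain auxiliary symbols that stand for other maps. We assume that its partial products have frequency some fixed power of $1/\e$.

\begin{prop}\label{prop:prog}
There is an alphabet, depending only on $A$, in which the operations of a program can be replaced by words of total length $O(\e^{-C})$, so that the following hold.
\begin{enumerate}
\item Each operation is $\approx$ the product of its word. The partial products of that word have frequency $\e^{-C}$.
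\item On the core, these partial products have size $O(\e^{1/4})$, and frequency $\zeta^{-C}$ in core units. For a non-fragile operation of frequency $\nu$, the latter bound is $\nu^C$.
\item Suppose that a letter $T'$ in position $k$ has noise $Y_{T'}+kY'_{T'}$, where $Y,Y'$ are polynomial Hamiltonians of bounded degree and size. Then there is $\kappa=O(\e^{-C})$ such that each maximal string of fragile operations, with product $T$, has response
\[
\approx T^*P'-P+\kappa\,\partial_TE
\]
on the core. Here $P,P'$ are polynomial Hamiltonians of bounded degree and of size $O(\e^{-C})$ in core units.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a cutoff.} Let $X=x\beta(I/\e^2)$, where $\beta$ is an even cutoff equal to $1$ on $[-50,50]$. Expand $\beta(I/\e^2)=\sum c_ke^{ikI}$. Since $X_1\circ e^{kU}=\chi\operatorname{Re}(ze^{ikI})$, we have
\[
X\approx\sum_{|k|\le b\e^{-2}}c_k\,X_1\circ e^{kU}.
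\]
By Lemma~\ref{lem:split}, the flow of $X$ is $\approx$ a product of $\e^{-C}$ steps. Within a step, the conjugating twists telescope. So a step consists of $O(b\e^{-2})$ flows of $U$ and $X_1$, each for time $O(\e^2)$ in core units. Its partial products have frequency $b^C$ on the core.

\emph{Step 2: operations.} We now use core units. Write the Hamiltonian of an operation as $\partial_xK_1+\partial_yK_2$, with $K_1,K_2$ compactly supported. Let $\varphi$ be a radial mollifier at scale $\nu^{-2}$ that is constant near $0$ and has many vanishing moments. Then $K_i$ is $\approx$ a Riemann sum for $K_i*\varphi$ with $\nu^C$ terms. The function $\partial_x\varphi$ is $X$ times a function of $I$. As in Step 1, it is $\approx$ a combination of $\nu^C$ twisted copies of $X$. Rotating by $v$ gives $\partial_y\varphi$.

By Lemma~\ref{lem:split}, the operation is $\approx$ a product of $\nu^C$ \emph{runs}. A run is a letter $v^{\pm1}$, a translation, or a flow of $U$ or $X$ for time $O(\nu^C)$. Throughout, the core stays in the region where $X=x$. This proves (1) and (2) for non-fragile operations.

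\emph{Step 3: affine noise.} For fragile operations, apply Lemma~\ref{lem:comp} with $s=\e^{1/2}$ to the standard letters and twist words. Then apply it with $s=\e^{1/4}$ to all letters of the resulting alphabet, and substitute.

Consider an inner word $\widehat T$ in the $k$th slot of length $l$. Its noise is the constant $Y+lkY'$ plus a part independent of $k$. So its response is $\approx T^*\psi_{k+1}-\psi_k+Z_T$. Here $\psi_k$ is affine in $k$, while $Z_T$ does not depend on $k$ and has a constant divergence that does not depend on $T$. On $|z|\le\e^{3/8}$, we may replace $Z_T$ by a Taylor polynomial. The outer application of the lemma then applies to the noise $Z_T$.

Thus an outer word in the $k$th outer slot has response $\approx T^*\psi_{k+1}-\psi_k+cE$, for a new affine $\psi_k$ and a constant $c$. Write $\psi_k=P_k+\kappa_{k-1}E$, with $P_k$ Hamiltonian. Since the response has divergence zero, it equals
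\[
T^*P_{k+1}-P_k+\kappa_k\,\partial_TE .
\]
The terms $P_k$ telescope. It remains to remove the affine drift of $\kappa_k$.

\emph{Step 4: the drift.} Consider $N$ runs, each a twist or translation for time at most $t$ in core units. Pad them to slots of a common length, and follow each by two more slots. If the run is a flow of $H$, fill these with $e^{t'H}$ and $e^{-t'H}$, written with the same digits. By \eqref{eq:euler}, the pair contributes a fixed multiple of $t'(\kappa_1-\kappa_0)H$. For a suitable $t'=O(Nt)$, independent of the noise, this cancels the effect on that run of the change in $\kappa_k$ since the first slot. Linear letters have $\partial_TE=0$ and need no correction.

Apply this first to each step from Step 1, where $Nt=O(b)$. Such a step then responds on the core like a translation, with a single value of $\kappa$. Next apply it to the fragile runs of the whole program, giving every run and every auxiliary symbol a slot. Now $Nt=O(\zeta^{-C})$. This proves (3), and the inserted pairs respect (1) and (2).
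\end{proof}

\section{Clusters}\label{sec:clus}

In this section, we construct families of maps over which polynomials sum to constants.

\begin{lemma}\label{lem:exact}
Given $r$, there is $N_0$ such that, for every $N\ge N_0$, any disk has $N$ area-preserving embeddings $\Phi_i$ in the plane, with disjoint images, such that $\sum P\circ\Phi_i$ is constant for all polynomials $P$ of degree at most $r$.
\end{lemma}

We call such a family, or an affine image of it, an \textbf{exact cluster}.

\begin{proof}
Let $p$ be a polynomial with $n>r$ simple positive roots and no others. Let $I_1(x),\dots,I_n(x)$ solve $p(I)=x$ for small $x$. In action-angle coordinates, take the $n^2$ maps
\[
(x,y)\mapsto\bigl(I_i(x),\ 2\pi k/n+y/I_i'(x)\bigr).
\]
Summing $P$ over $k$ gives a polynomial in $I_i$ of degree less than $n$. The sum over $i$ is then independent of $x$. Conjugating by a homothety enlarges the domain. Finally, take disjoint translates of such families with the coprime sizes $n^2$ and $(n+1)^2$.
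\end{proof}

The next lemma executes a letter without losing the cancellation. Fix a letter $\varrho$ whose germ is a matrix in $SL_2(\Z)$ satisfying $\varrho^2-\varrho+1=0$.

\begin{lemma}\label{lem:rows}
Fix an alphabet and integers $r,q$. Consider a finite sequence of indices $n$, called \textbf{rows}, of which sufficiently many are marked, no two adjacent. We can cut it at marked rows into three blocks, choose points $c_n$, and assign row maps $S_n^T$ to each letter $T$, so that the following hold.
\begin{enumerate}
\item The $x$-coordinates of the $c_n$ are as far apart as we like, and so are the $y$-coordinates. The map $S^T_n$ is the identity unless $n$ is marked.
\item The products over the three blocks are $\varrho^2T$, $\varrho^{-1}$ and $\varrho^{-1}$.
\item Within each block, put $\phi^0_{n+1}=S_n^T\phi^0_n$, starting from $\id$, $\varrho^2$ and $\varrho T$ respectively. Put $\phi_n^2=S_n^T\phi_n^0$. Let $\phi_n^1$ be $\phi_n^2$ if $S_n^T$ is horizontal, and $\phi_n^0$ otherwise. Then for $i=0,1,2$ and $\deg P\le q$, the derivatives of $\sum_nP(c_n+\phi_n^i)$ of orders $1,\dots,r-1$ vanish at $0$.
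\end{enumerate}
\end{lemma}

\begin{proof}
Write the maps in (2) as products of row maps, one per marked row. At the start of the first block, insert null words $g^{-1}S^{-1}Sg$, which we call \emph{pulses}. Here $g$ has germ in $SL_2(\Z)$, and the germ of $S$ is a polynomial shear that fixes $0$. These polynomials are the unknowns.

Denote the sums in (3) by $\Sigma_i$. We impose the conditions on $\Sigma_0$, $\Sigma_1-\Sigma_0$ and $\Sigma_2-\Sigma_1$. The second holds identically for functions of $y$, and the third for functions of $x$. Both also hold for linear $P$, because near $0$
\[
\sum_n(\phi_n^2-\phi^0_n)=(\varrho^2T-\id)+(\varrho-\varrho^2)+(T-\varrho T)=(\varrho^2-\varrho+1)(T-\id)=0 .
\]
We discard these identities.

Write $\phi(z)=s\widetilde\phi(z/s)$, use $z/s$ as the variable, and divide the equations by $s$. In terms of the rescaled jets, they extend smoothly to $s=0$, where $P(c_n+\phi_n)$ is replaced by $\nabla P(c_n)\cdot\widetilde\phi_n$. At $s=0$, they are affine in the unknowns.

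Consider a horizontal pulse with rescaled displacement $f$, applied at row $n$ and undone at row $n'$. Its contribution to the three conditions is $f(y\circ g)$ times
\[
\Bigl(\ \sum_{n<k\le n'}P_x(c_k),\quad P_x(c_n)-P_x(c_{n'}),\quad 0\ \Bigr).
\]
Vertical pulses are analogous. Suppose that a triple $(P_0,P_1,P_2)$ annihilates these vectors for all positions of the points. Varying $c_{n+1}$ and $c_n$ shows that $(P_0)_x$ and $(P_1)_x$ are constant, and then $(P_0)_x=0$. Likewise $(P_0)_y=0$ and $(P_2)_y$ is constant. So the triple is one of the discarded identities.

Hence boundedly many pulses in generic position span the remaining conditions. Repeat them for enough $g$ that the functions $f(y\circ g)$ span all jets modulo constants. The linear part at $s=0$ is now surjective, and it does not depend on $T$. The rescaled jets of the other rows stay bounded when $\e\ll s$. The implicit function theorem gives a bounded solution for a fixed small $s$.
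\end{proof}

\section{Arrays}\label{sec:arr}

In this section, we use a small number of operations to act at very small scales and at many places at once. Distances are in core units.

Fix a radial bump function supported in a small disk $\Omega$ in the core, away from everything else. We give a Hamiltonian mean zero by adding a multiple of this bump. These extra flows commute with all other maps below, and we suppress them until Section~\ref{sec:self}.

\subsection{Parallel flows}

\begin{lemma}\label{lem:bracket}
Suppose that $K_0=x+y$ on a square. The flow of any Hamiltonian of mean zero supported in the square, such that it and its flow have frequency $\nu$, is $\approx$ a product of $\nu^C$ short flows of $K_0$. These are conjugated by short flows of functions $f(x)$ and $g(y)$, where $f'(x)g'(y)$ is supported in the square. The conjugating Hamiltonians need only have this form near the support of $K_0$.
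\end{lemma}

\begin{proof}
We have $\{f,\{g,K_0\}\}=\pm f'g''$ and $\{g,\{f,K_0\}\}=\pm f''g'$. Write the Hamiltonian as $\partial_xK_1+\partial_yK_2$, and expand $K_1$ and $K_2$ in Fourier series times a product cutoff. Then use difference quotients and Lemma~\ref{lem:split}.
\end{proof}

Fix a disk in the core whose radius does not depend on $\e$, and use coordinates in which it is $|z|\le100$. All operations below are supported in it. Let $Z$ be odd and $1$-periodic, with $Z(t)=t$ for $|t|\le0.4$. Let $\mathsf B$ be the composition, in this order, of cutoffs of the maps
\[
(x-y/b,\ y),\qquad(x,\ y+Z(bx)),\qquad(y,\ y/b-x).
\]
It has frequency $b$. For integers $|k|\le b/20$, it equals $(bx-k,\,(y-k)/b)$ where $|bx-k|\le0.3$ and $|y|\le0.1$. Its conjugate $\mathsf B_\perp$ by a quarter turn magnifies vertically.

An \textbf{array of level $J$} is the set of points $(\sum_{i\le J}k_ib^{-i},0)$, where each $k_i$ ranges over some set of integers in $[-b/20,b/20]$. Its \textbf{boxes} are the squares of side $b^{-J}/2$ about these points. The level is always bounded.

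\begin{lemma}\label{lem:array}
Consider a Hamiltonian of mean zero supported in a box, such that it and its flow have frequency $b$ in units $b^{-J}$. Its flow, applied in all boxes of the array, is $\approx$ a product of $O(b^C)$ operations of frequency $b^C$. The partial products have frequency $b^{J+C}$. For a single box, the mean need not be zero.
\end{lemma}

\begin{proof}
Let $K^*=(x+y)\chi(x)\chi(y)$, where $\chi$ is even, equals $1$ on $[-\frac15,\frac15]$ and is supported in $(-\frac14,\frac14)$. We realize its flow in the boxes of level $i$ by induction on $i$. Level $0$ is an operation.

At level $i$, use Lemma~\ref{lem:bracket} in units $b^{-i}$, with $K_0$ equal to $1/b$ times the Hamiltonian of level $i-1$. The conjugating shears are operations of frequency $b$, conjugated by $\mathsf B^{i-1}$ or $\mathsf B_\perp^{i-1}$. These two maps are affine on all boxes of level $i-1$, and they have frequency $b^{i-1}$ everywhere. So all the vector fields involved are bounded in units $b^{-i}$.

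We may therefore take $\nu=b^{1/J}$ at every level but the last, where we use the given Hamiltonian and $\nu=b$. The number of operations is $O(b^C)$. A partial product consists of boundedly many maps of frequency $b^C$ in units $b^{-J}$, followed by one partial magnification. This gives the bound on its frequency.

For a single box, let $\varphi_i$ be a bump of integral $1$ at level $i$. Subtract a multiple of $\varphi_J=\varphi_0+\sum_{i<J}(\varphi_{i+1}-\varphi_i)$. Each term is covered by the cases above, and Lemma~\ref{lem:split} combines them.
\end{proof}

Any product of digit sets is a disjoint union of boundedly many translated arrays, so the lemma applies to it as well.

\subsection{Atoms}

An \textbf{atom} is a Hamiltonian isotopy that is bounded, and has bounded support, in an affine frame $s\times s'$. Here $s\le s'$, the side $s$ is at least a fixed power of $\e$, and $s'$ is smaller than a suitable constant.

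For example, let $\phi_s$ be a ramp of width $s$. Then $\phi_{s/2}\phi_s^{-1}$ is bounded and has bounded support in the frame $s\times1$. So a rescaled ramp is a product of logarithmically many atoms.

To make an atom round, we use a \textbf{squeeze} by $t=\sqrt{s'/s}$. Factor $t$ into boundedly many numbers $t_i\le b$. For each, form $\mathsf B$ with $t_i$ in place of $b$, and with $Z$ nondecreasing and constant outside $[-\frac12,\frac12]$. Shrink these stages by homotheties, each by a large constant relative to the previous one. Their product is $(tx,y/t)$ on a rectangle $|x|\le c/t$, $|y|\le c$.

Consider a point of the \textbf{sector} $|y|\le c+10|x|$. If a stage sends it into the support of the next, then the formulas force $Z$ to be small there. So that stage acts linearly near the point and keeps it in the sector. Thus each point of the sector is either squeezed linearly throughout, or meets one nonlinear stage and is never moved again.

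\begin{lemma}\label{lem:atom}
An atom is $\approx$ a product of $O(b^C)$ operations of frequency $b^C$. Each partial product $H$ has the following properties.
\begin{enumerate}
\item $H$ has frequency $b^C/s$.
\item If $\jmath$ maps into the sector and has bounded derivatives when its values are measured in the frame $s\times s'$, then $H\circ\jmath$ has frequency $b^C$.
\item On the part of the sector where $|x|\ge\eta$, the map $H$ has frequency $b^C/(\eta^2s')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Squeeze, apply Lemma~\ref{lem:array} in a still smaller disk at scale $\sqrt{ss'}$, and undo the squeeze. This gives (1). Statement (2) follows from the alternative above. For (3), a point with $|x|\ge\eta$ is expelled before the linear factor exceeds $1/\eta$. If it is never expelled, then $t\le1/\eta$ and (1) applies.
\end{proof}

\subsection{Writing the letters}

Let $L$ be a power of $b$ with $L^3\ll b^J$, and work in units $b^{-J}$. The \textbf{sites} are the points $(d,0)$, where $d=d_0+d_1L+d_2L^2$ and $0\le d_i<L$.

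Let $\mathbf u_0,\dots,\mathbf u_{L-1}$ be a \textbf{tape} with boundedly many possible symbols. Suppose that each site has a \textbf{type} $\tau(d)$, and that each type is defined by three conditions $\mathbf u_{d_i}\in\mathcal S_i$. Suppose also that each type determines a letter. At each site, with letter $T$, place a copy $\zeta(c_n+\DD)$ of $\DD$ for every row, and apply $S_n^T$ to it. Call the resulting map $M_2$.

Fix a Hamiltonian map $\Theta$ of mean zero in a box that is a small nonzero translation on $|z|\le\frac15$. A \textbf{look-up} applies $\Theta$, or $\Theta^{-1}$, at all sites with $\mathbf u_{d_i}\in\mathcal S$, for given $i$ and $\mathcal S$.

A look-up can be performed by reading the tape. For $k=0,\dots,L-1$, do the following: if $\mathbf u_k\in\mathcal S$, apply $\Theta^{\pm1}$ on the array $\{d_i=0\}$; then, in any case, translate by $-L^i$ sites. Finally, undo the total translation. This uses nine \textbf{subroutines}, each of $O(b^C)$ operations, which do not depend on the tape.

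\begin{lemma}\label{lem:write}
The map $M_2$ is $\approx$ a program, with look-ups as auxiliary symbols, that does not depend on the tape. It has the following properties.
\begin{enumerate}
\item Its partial products have frequency $b^J\zeta^{-C}$.
\item The non-fragile operations have frequency $b^C$. During them, and during look-ups, the partial product near the row centers of any one site is $\Psi\circ S$. Here $\Psi$ has frequency $b^{J+C}$, and $S$ applies no row maps, the horizontal ones, or all of them.
\item At the start of a fragile operation, the partial product near the row centers of a site is a map depending only on its type, in coordinates centered at the site, followed by $(b^{-J}x,b^Jy)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat one type at a time. Let $\Theta_0,\Theta_1,\Theta_2$ be its look-ups. If $K$ is the same bounded Hamiltonian of mean zero at all sites, then
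\[
(\Theta_2^*-1)(\Theta_1^*-1)(\Theta_0^*-1)K
\]
is supported at the sites of this type. Taking $K$ quartic near the center, we obtain a Hamiltonian $K_0$ at these sites that equals $x+y$ on $|z|\le0.1$ and is supported in $|z|\le0.15$. We likewise obtain a map $V$, supported in $|z|\le0.01$ at these sites, that translates the rows by $(0,c)$. Their flows are available by Lemmas~\ref{lem:split} and~\ref{lem:array}.

The only fragile operations are the following. To apply a horizontal shear of frequency $\zeta^{-C}$ across all sites, conjugate one operation by $\mathsf B_\perp^J$, and mark that operation. For a shear in another direction, first rotate the disks $|z|\le\frac15$ at all sites, using Lemma~\ref{lem:array}.

Let $k$ be the sum of the Hamiltonians of the horizontal row maps. The row centers have distinct heights, so $k$ agrees near them with a single function $g(y)$, supported in $|y|=O(\zeta)$. Put $g_c(y)=g(y-c)$ and
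\[
\beta_t=V^{-1}e^{tg_c}\,V\,e^{-tg_c}.
\]
This isotopy is supported at the sites of our type, and agrees with $e^{tk}$ near the row centers. So $\beta_t^{-1}e^{tk}$ has a Hamiltonian of mean zero that is bounded in units $\zeta$ and vanishes within distance $c'\zeta$ of the centers.

Write that Hamiltonian as a sum of $O(\zeta^{-2})$ terms of mean zero, supported in squares of side $c''\zeta$ away from the centers. This can be done with a partition of unity, passing the means along chains of squares. If $c''$ is small, each square can be oriented so that the two strips through it miss the centers. Now apply Lemma~\ref{lem:bracket} with $K_0$. Its conjugating shears fix neighborhoods of the centers, and its flows of $K_0$ only translate them slightly. Follow the result by $\beta_1$.

We then treat the vertical row maps in the same way, after a quarter turn. Near the centers, the only changes of state are rigid motions of a whole site and the applications of $e^{g_c}$. This gives (2) and (3), and (1) follows from Lemma~\ref{lem:array}.
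\end{proof}

\section{The Self-Reproducing System}\label{sec:self}

In this section, we construct a system $G=F\circ M$ that induces a very close copy of itself.

Let $\iota(x,y)=(\zeta x,cy)$, where $c$ is a constant so small that $\iota(\DD)$ lies in the interior of $D_0\cap F(D_0)$. We arrange that $c/\zeta=4^k$ for an integer $k$. Then $\iota a^k$ is a homothety on the core, and we use it to regard the core as a disk in $D_0$. We place $\Omega$ away from the eigenlines of $\Lambda$.

\subsection{Three channels}

The first channel has length $2$. In core units, its $\delta$ is a small constant, $\sigma=\e^5$, and $w,\ell\asymp\rho$. Its cells lie in disks of radius $O(\rho)$ about the origin and the points of the chord. We call these disks \textbf{stations}.

The second channel is long and independent of $\e$. We insert its modification of $F$ in the initial cells of the first channel. The two composite tubes then consist of affine copies of $D_0$ or $D_1$ of size $\asymp\rho$, which we call \textbf{ribbons}. Each tube visits each station as many times as we like.

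The third channel has length $m$, with $w\asymp1/m$ and the other parameters fixed. We insert its modification at the central station, in one ribbon near the middle of each composite tube. Let $W$ be the resulting system. It still induces $F$, and from now on \emph{cells} are those of its two tubes.

One step along the third channel is one \textbf{round} through the ribbons of the first tube, starting just after this insertion. We number the rounds from the middle of the third channel. The ribbons at the central station, in the order of a round, are the rows of Lemma~\ref{lem:rows}. We use the alphabet of Proposition~\ref{prop:prog}, and take $q$ so large that $\zeta^{q/2}\le\e^r$. The \textbf{site} $d$ consists of all cells visited during the first and third blocks of round $d$ and the second block of round $d-1$.

Cut both composite tubes at the marked rows and at the insertion of the third channel. Choose the cuts so far apart that each piece visits each station at least $N_0$ times. The ribbons of one piece at one station form a \textbf{group}. At each station, choose an atom of size $O(\rho)$ that takes each group to an exact cluster. Such atoms exist by the extension theorem for area-preserving embeddings of disks. Where consecutive stations differ by a translation, we use the same atom. Let $\Gamma'$ be the product of these atoms.

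Let $z_1,\dots,z_f$ be the \textbf{far} stations, meaning those at distance more than $1/(2\mu)$ from the origin. Define $\Gamma''$ to be $\id$ near $z_1$, and inductively $F\Gamma''W^{-1}$ near $z_{i+1}$. It is affine on each station, with distortion $O(\e^{-3})$. For $\Gamma=\Gamma''\Gamma'$, we have
\[
\Gamma W\Gamma^{-1}=F\circ M_1 .
\]
The steps from $z_1,\dots,z_{f-1}$ are now unmodified. So $M_1$ is a product of $O(\log(1/\e))$ atoms in the core.

Next, choose an atom of size $O(\rho)$ that stacks the rows horizontally. It places the point $\iota(z)$ of the cell in row $n$ at site $d$ at
\[
\bigl(w'(d+\zeta(c_n+z)_x),\ \ell'(c_n+z)_y\bigr),\qquad w'\asymp\rho/m,\quad \ell'\asymp\rho.
\]
It also places the central ribbons of the second tube so that their cells are \textbf{upright}, that is, bounded in the frame $\rho/m\times\rho$. Follow it by a squeeze that produces the configuration of Lemma~\ref{lem:write}. We round $m$ so that the spacing of the sites is a power of $b$. Call the composition $\Xi$. We realize $\Xi$ and $M_2$ in a disk that meets no other station.

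Finally, set
\[
M=M_\Omega\circ M_1\circ\Xi^{-1}M_2\,\Xi,\qquad G=F\circ M.
\]
Here $M_\Omega$ is the flow in $\Omega$ that makes the Calabi invariant of $M$ vanish. It is $C^1$-small because $\delta$ is small. Since all operations have Calabi invariant zero, the flows suppressed in Section~\ref{sec:arr} multiply to $\approx M_\Omega$.

From now on we use the coordinate $\iota^{-1}$ on $D$. Let $j$ be the composition of the three channel charts with $\Gamma$, and let $\mathcal R(S)$ denote the system induced in this chart. Let $T_d$ be the letter at site $d$. Lemma~\ref{lem:rows}(2), including the incomplete first and last rounds, gives
\[
\mathcal R(G)=F\circ H_+,\qquad H_+=\varrho\,T_{L^3-1}\cdots T_0\,\varrho^{-1}.
\]

\subsection{The tape}

\begin{prop}\label{prop:tape}
The tape and the types can be chosen so that $H_+\approx M$.
\end{prop}

\begin{proof}
Lemmas~\ref{lem:atom} and~\ref{lem:write} give a program for $M$ that does not depend on the tape. In addition to the marks from Lemma~\ref{lem:write}, mark as fragile all operations of $M_1$, of the stacking atom, and of its inverse. The squeeze in $\Xi$ is not fragile.

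Convert the program to a word by Proposition~\ref{prop:prog}. Each look-up remains one symbol, followed by the word for its final translation. Conjugate this word by $\varrho^{-1}a^k$, and put $\id$ at both ends. Call the result $\mathbf p$. Convert the nine subroutines to words as well.

All these lengths are $O(\e^{-C})$ with $C$ absolute. So we can fix $L$ in advance and pad each word to length $L$. Let $\mathbf s_i$ list the $i$th letters of the nine subroutines, together with a flag that records whether $i=0$. Define
\[
\mathbf u_i=(\mathbf p_i,\mathbf s_i),\qquad\tau(d)=(\mathbf p_{d_2},\mathbf u_{d_1},\mathbf s_{d_0}).
\]

The type determines the letter by the following rule. If $\mathbf p_{d_2}$ is a letter, then $T_d$ is that letter when $d_0=d_1=0$, and is $\id$ otherwise. If $\mathbf p_{d_2}$ is a look-up, then it and $\mathbf u_{d_1}$ select a subroutine, and $T_d$ is the corresponding entry of $\mathbf s_{d_0}$.

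The set of possible types and this rule do not depend on $\mathbf p$ or $\mathbf s$, so the definition is not circular. The $L^2$ sites with a given $d_2$ perform the symbol $\mathbf p_{d_2}$. Hence $H_+\approx M$.
\end{proof}

\subsection{The motion of the cells}

Put $H_d=T_{d-1}\cdots T_0\varrho^{-1}$. A site is \textbf{active} if it belongs to the program for $M$, rather than to the conjugating letters or the outer padding. We also regard an active site as a \textbf{time} in the execution of $M$, which is fragile or not.

Let $\Phi_t=G^t\circ j$ parametrize the cells. Write $\Phi_t=\jmath_t\circ H$, where $H=H_d$ for cells at an active site $d$, $H=H_+$ for later cells of the first tube, and $H=\id$ otherwise. At time $k$, the cell has been moved to $H_k\circ\jmath_t$.

We call a group \textbf{intact} at a given time if it is the image of its exact cluster under a map of frequency $\e^{-C}$. These clusters have size $O(\rho\e^{-C})$. Both exponents are absolute, and we choose $\rho$ so small that the frequency times the size is $O(\e)$.

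\begin{prop}\label{prop:motion}
Up to $\approx$, the following hold at each active time $k$.
\begin{enumerate}
\item Groups outside the core are intact.
\item For cells in the core, $H_k\circ\jmath_t$ has size $O(\e^{1/4})$ and derivatives $O(\e\zeta^{-Ci})$ of order $i\ge1$.
\item If $k$ is not fragile, all groups outside the central station are intact. Near $0$, the rows of each active site are $\Psi(\zeta(c_n+\phi_n^i))$, for some $i$ and some map $\Psi$ of frequency $\zeta^{-1/2}$.
\item If $k$ is fragile, then for cells in the core at active sites $d$, the jet of $H_k\circ\jmath_t$ at $0$ depends only on the ribbon, on $\tau(d)$, and smoothly on $d$. Its first two derivatives in $d$ are $O(\e^{-C}/m)$ and $O(\e^{-C}/m^2)$. This $C$ depends on $\rho$ but not on $m$.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (1) is Proposition~\ref{prop:prog}(1). Non-fragile times occur only in the squeeze, its inverse and $M_2$, which precede $M_1$ and meet only the central station. So (3) follows from Lemma~\ref{lem:write}(2), Proposition~\ref{prop:prog} and \eqref{eq:small}.

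For (2), Proposition~\ref{prop:prog}(2) reduces us to showing that each cell has frequency $\zeta^{-C}$ in core units between operations. The cells are upright before the squeeze in $\Xi$. Each point is then expelled, or lands where its cell is bounded in units $b^{-J}$. So Lemma~\ref{lem:write}(1) gives the bound during $M_2$. For the atoms there are three cases.

First, the plateau atoms of the first channel, including those transported to $z_f$, have sides at least $\e^C$. By the choice of $\rho$, all cells are smaller than this, and Lemma~\ref{lem:atom}(1) applies.

Second, the remaining atoms lie within $O(\delta)$ of the origin, and we realize them in disks that miss the far stations. Apart from the factors of the ramps of the third channel, their sides are at least a constant times $\rho$. For the round ones, Lemma~\ref{lem:atom}(1) applies. For the factors of a ramp of the first channel, the cells lie in the sector, since the stations approach the eigenlines. They are bounded in the frame of the factor, since the previous factors act on them by vertical shears. So Lemma~\ref{lem:atom}(2) applies.

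Third, we realize the ramps of the third channel in a disk that meets only the central station. We first conjugate by an atom of size $O(\rho)$ that makes all cells there upright, and puts the sites in the other ribbons at horizontal distance $\asymp\rho$ from the ramp. The sites in the same ribbon are already at such a distance. Then Lemma~\ref{lem:atom}(2) applies again.

For (4), note that consecutive sites in a ribbon differ by a translation of size $O(1/m)$. Near the sites, all the partial products of atoms have frequency $\e^{-C}$, by Lemma~\ref{lem:atom}(1) in the first two cases and by Lemma~\ref{lem:atom}(3) in the third. Within $M_2$, Lemma~\ref{lem:write}(3) gives the spacing $b^{-2J}\asymp\rho^2/(m\zeta)$.
\end{proof}

\section{The Trapping Region}\label{sec:trap}

In this section, we show that renormalization contracts perturbations of $G$, and we prove Theorem~\ref{thm:main}.

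\subsection{The linear estimate}

Let $\mathsf a$ be the Jacobian of $j$. The first variation of $\mathcal R(G\circ e^h)$ has Hamiltonian
\[
\mathcal Lh=\mathsf a^{-1}\sum_th\circ\Phi_t ,
\]
where the sum runs over one tube for each component of $D$. Hamiltonians are taken modulo constants. The sum telescopes on coboundaries, so $\mathcal L\,\partial_G\psi\approx\partial_G(j^*\psi)$ for smooth $\psi$.

A \textbf{decomposition} of $h$ consists of its restriction $h_\flat$ to $D_1$ and an expression
\[
h|_{D_0}=h_-+\sum_{d\text{ active}}h_d\circ H_d+h_+\circ H_+ ,
\]
together with a splitting of the Taylor polynomial of $h_d$ at $0$, of degree less than $r$, as
\[
p_{\tau(d)}+d\,p'_{\tau(d)}+q_d .
\]
Let $\mathsf J$ be the largest norm of the $p_\tau$ and $p'_\tau$, and let $\mathsf Q$ be the largest norm of the $q_d$. Let $\mathsf N$ be the maximum of $\mathsf J$, $\mathsf Q$ and the $C^r$ norms of $h_\flat$, $h_\pm$ and the $h_d$.

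\begin{prop}\label{prop:lin}
There is $K=\e^{-C}$, with $C$ depending on $\rho,L,m$, such that $\mathcal Lh-\partial_G\psi$ has a decomposition with
\[
\mathsf N'\le K(\mathsf J+\mathsf Q+\e^{r/5}\mathsf N),\qquad
\mathsf J'\le K(\mathsf Q+\e^{r/5}\mathsf N),\qquad
\mathsf Q'\le\e\,\mathsf Q+K\e^{r/5}\mathsf N .
\]
Here $\psi$ is smooth, has constant divergence, and has $C^{r+2}$ norm at most a power of $1/\e$ times $\mathsf N$.
\end{prop}

\begin{proof}
A function $g$ contributes to the new decomposition the sums of $\mathsf a^{-1}g\circ\jmath_t$ over the cells of each active site, and over the three remaining sets of cells. Call a contribution \emph{small} if these sums are $O(K\e^{r/5}\mathsf N)$ in $C^r$. We put the Taylor polynomials of small contributions into the new $q_d$. The factor $K$ absorbs $\mathsf a^{-1}$, the numbers of cells and times, and $\zeta^{-Cr}$.

\emph{Step 1: intact groups.} Corresponding cells in a group belong to the same site and carry the same product of row maps. By Lemma~\ref{lem:exact}, the Taylor polynomial of $g$ sums to a constant over them. For an intact group, the remainder is $O(\e^r)$ in $C^r$. So $h_\flat$ and $h_-$ make small contributions, and so does every term on the cells outside the core.

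For $h_+$, we have $h_+\circ H_+\circ\Phi_t=g\circ\Phi_{t+1}$, where $g=h_+\circ H_+M^{-1}F^{-1}$. We attribute this term to the next cell. All groups cancel again, leaving only $g\circ j\circ\mathcal R(G)-g\circ j$. Replacing $g$ by its Taylor polynomial gives a smooth coboundary and a small remainder. The same applies to any function of frequency $\e^{-C}$ that is inserted at the beginning or end of the program.

\emph{Step 2: remainders.} Only cells in the core are left. By Proposition~\ref{prop:motion}(2), the Taylor remainder of $h_k$ has $C^r$ norm $O(\e^{r/4}\zeta^{-Cr}\mathsf N)$ on them. So we may replace each $h_k$ by its Taylor polynomial.

\emph{Step 3: non-fragile times.} A polynomial inserted at such a time contributes at most $K$ times its norm to $\mathsf N'$. We claim that the Taylor polynomials of this contribution are small. By Proposition~\ref{prop:motion}(3) and Step 1, only the rows matter. Compose the polynomial with $\Psi$ and expand to degree $q$. The polynomial part cancels by Lemma~\ref{lem:rows}(3), and the remainder has jets $O(\zeta^{q/2})=O(\e^r)$.

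\emph{Step 4: the terms $p,p'$ at fragile times.} Combine the $L^2$ sites with a given $d_2$. By the definition of $\tau$, the letter $\mathbf p_{d_2}$ receives a polynomial noise that depends only on that letter and affinely on $d_2$. So Proposition~\ref{prop:prog}(3) applies.

Its boundary terms $P,P'$ occur at non-fragile times or at the ends of the program, where Steps 1 and 3 handle them. Add and subtract the noise $\kappa\,\partial_{T_k}E$ at the non-fragile times. One copy is covered by Step 3. The other combines with the fragile strings to give $\approx\kappa\,\partial_ME$. This differs from the coboundary $\kappa\,\partial_GE$ by a constant field on $D_1$, which is covered by Step 1.

\emph{Step 5: the terms $q_k$ at fragile times.} They contribute at most $K\mathsf Q$ in $C^r$. By Proposition~\ref{prop:motion}(4), their Taylor polynomials at sites of a given type are affine in $d$, up to an error of size
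\[
L^3\cdot\mathsf a^{-1}\cdot\e^{-C}(L^3/m)^2\,\mathsf Q\ \le\ \e^{-C}L^9m^{-1}\,\mathsf Q .
\]
Here $C$ does not depend on $m$, since $\mathsf a^{-1}\le\e^{-C}m$. We choose $m$ so that this is at most $\e\,\mathsf Q$. The affine part goes into $\mathsf J'$.
\end{proof}

Now fix $r$ so large that $(K/\e)^3\e^{r/5}\le1$. By Proposition~\ref{prop:lin}, one application of $\mathcal L$ multiplies
\[
\mathsf N+(K/\e)\,\mathsf J+(K/\e)^2\,\mathsf Q
\]
by $O(\e)$, modulo coboundaries. Start from the decomposition with $h_-=h|_{D_0}$. Summing a decomposition costs a power of $1/\e$ in $C^r$. So there is an integer $k$, independent of $A$, such that for every $h$
\begin{equation}\label{eq:contract}
\|\mathcal L^kh-\partial_G\psi\|_{C^r}\le\e\|h\|_{C^r},\qquad\|\psi\|_{C^{r+2}}\le\e^{-C'}\|h\|_{C^r}.
\end{equation}
From now on, $C'$ may depend on $r$ and $k$, but not on $A$.

\subsection{The nonlinear estimate}

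\begin{thm}\label{thm:trap}
For large $A$ and small $\e$, there is a $C^r$ neighborhood $\mathcal U$ of $G$ in the space of systems with the following property. For $S\in\mathcal U$, the system $\mathcal R^k(S)$ is conjugate, by a map close to the identity, to an element of $\mathcal U$. Every $S\in\mathcal U$ is $n$-sound for all $n$.
\end{thm}

\begin{proof}
Write $S=G\circ e$, and let $|e|_i$ be the $C^i$ distance from $e$ to the identity. Since $e$ preserves area, $e-\id$ is a Hamiltonian field $h$ up to $O(\e^{-C'}|e|_r^2)$ in $C^{r-1}$. We have
\[
\mathcal R^k(S)=\mathcal R^k(G)\circ\prod\Phi^{-1}e\,\Phi ,
\]
where $\Phi\approx\Phi_{t_1}\cdots\Phi_{t_k}$ runs over the $k$-fold cells. Also $\mathcal R^k(G)\approx G$ by Proposition~\ref{prop:tape}. In $C^{r-1}$, the product equals $\id+\mathcal L^kh$ up to $\e^{-C'}(|e|_r^2+\e^A)$.

Conjugate by the flow of the field $\psi$ from \eqref{eq:contract}. It has constant Jacobian, so the result is a system $G\circ e'$, and
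\[
|e'|_{r-1}\le\tfrac14|e|_{r-1}+\e^{-C'}\bigl(|e|_r^2+\e^A\bigr).
\]

In the derivative of order $r$, the terms that contain $D^re$ are bounded by a constant times $\sum\|D\Phi^{-1}\|\,\|D\Phi\|^r|e|_r$. By Proposition~\ref{prop:motion}, each composition $H\circ\jmath_t$ has derivative $O(\e^{1/2})$. So this sum is at most $K^k\e^{(k-1)r/2-Cr}|e|_r$, with $C$ depending on $\rho,L,m$. For large $k$, we obtain
\[
|e'|_r\le\tfrac14|e|_r+\e^{-C'}\bigl(|e|_{r-1}+|e|_r^2+\e^A\bigr).
\]
Hence, for large $A$, the set
\[
\mathcal U=\bigl\{\,|e|_{r-1}<\e^{A/2},\ \ |e|_r<4\e^{A/2-C'}\bigr\}
\]
is mapped into itself.

We prove soundness by induction on $n$, for all elements of $\mathcal U$ at once. The systems $\mathcal R^i(S)$ with $i\le k$ are $\e^{A/4}$-close to $G$. Conjugation by $\Gamma$ does not affect soundness, since $\Gamma$ is supported in the interior of $D\cap F(D)$. After this conjugation, $\mathcal R$ is the composition of three inducings, each of the kind treated in Lemma~\ref{lem:sound}. Applying that lemma $3k$ times completes the induction.
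\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $\e$. Let $S\in\mathcal U$. By Theorem~\ref{thm:trap}, for every $i$ some iterate $S^{n}$ with $n\ge2^i$ is conjugate, on a small box, to an element of $\mathcal U$. The conjugacy is a composition of $i$ charts with uniformly bounded derivatives and inverse derivatives. Thus $\|DS^n\|\le e^{O(i)}$ on that box. So $S$ is not a return map of any Anosov diffeomorphism or flow.

\begin{proof}[Proof of (2)]
The set $D\cup F(D)$ embeds in $\R^2/\Z^2$, where $F$ agrees with the automorphism $\Lambda$. Put $f=\Lambda\circ M$. Any area-preserving map $C^r$-close to $f$ restricts to an element of $\mathcal U$, so it is not Anosov. Each of its periodic orbits either stays in $D$, or consists of maximal orbits in $D$ and steps with derivative near $\Lambda$. By soundness, it is hyperbolic.
\end{proof}

\begin{proof}[Proof of (1)]
We recall how to change a return map. In a flow box with Reeb time $t$, adding $H_t\,dt$ to the contact form composes the passage through the box with the Hamiltonian flow of $\pm H_t$. The new form is contact if $H$ is $C^1$-small.

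The flow of $\lambda$ is transitive on each component of the manifold. Choose a closed orbit with a positive multiplier larger than $\mu$. Choose a small transverse disk, with Darboux coordinates in which its eigenlines are those of $\Lambda$. After a $C^1$-small area-preserving change of the return map, which keeps the flow Anosov, the return map is $\Lambda^s$ near $0$, for some real $s\ge1$.

By transitivity, applied if necessary to the cover that orients the unstable bundle, there is a homoclinic orbit that leaves along the ray of $h$, returns along the ray of $h'$, and preserves the orientation of the unstable direction. Rescale the eigenlines so that its two halves pass through equal multiples of $h$ and $h'$. Then shrink the disk so that the excursion does not meet it. The derivative of the excursion becomes $\Lambda^{sk}B\Lambda^{sk}$, with $B$ fixed and $k$ large, and the derivative of every return to the disk becomes strict. A further $C^1$-small change makes the excursion affine near the homoclinic point.

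A positive matrix of determinant one with diagonal entries greater than $1$ is a product of three positive shears. So every half-step along the homoclinic orbit has a plateau map, and the construction of Section~\ref{sec:chan} applies. Using $j\Lambda j^{-1}$ in its step (3), we obtain a channel that induces exactly $F$. Insert $jMj^{-1}$, so that it induces $G$.

Let $\delta\to0$, keeping $\ell/w$ and the length of this channel fixed. The modification is a product of boundedly many Hamiltonian maps. Each is supported in disjoint disks whose radii tend to zero, and the velocities tend to zero as well. So it is realized by a smooth contact form $\lambda'$ that is as $C^1$-close to $\lambda$ as we like.

Now consider a form that is $C^{r+2}$-close to $\lambda'$. In a nearby Darboux chart, its induced system lies in $\mathcal U$. So its flow is not Anosov. Outside the modification, its flow is $C^1$-close to an Anosov flow and preserves the same cone fields. Hence the closed orbits that avoid the modification are hyperbolic, and the unmodified returns to the disk are strict. The proof of Lemma~\ref{lem:sound}, together with Theorem~\ref{thm:trap}, shows that the remaining closed orbits are hyperbolic. We may take $r_0=r+2$.
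\end{proof}

\appendix
\section{Detection of Noise}\label{sec:app}

In this appendix, we prove Lemma~\ref{lem:rigid}. Write $Y(T)$ for the response near $0$ of a word $T$, so that $Y(T'T)=Y(T)+T^*Y(T')$. Call a quantity \emph{detected} if it is $O(\e^{-C}\max|R_i|)$. We include among the null words $\id$ and all words $T^{-1}T$.

\emph{Relations among germs.} Suppose that a word of bounded length has trivial germ. Add its product $T$ as a letter. This gives a null word, and it remains to detect $Y_T$. After doing this for boundedly many words, add letters $u',v'$ that have the germs of $u,v$ and are supported where all these letters $T$ are trivial. Their commutators with $T$ are null, and they detect $(u^*-1)Y_T$ and $(v^*-1)Y_T$. No nonconstant polynomial is invariant under both $u$ and $v$, so $Y_T$ is detected.

We may therefore use any bounded set of bounded relations among germs. In particular, it suffices to treat $a,u,v$ and the letters $S_{d,p}=e^{\e^pX_d}$ for $d=1,4$.

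\emph{Linear letters.} We use the relations
\[
ua=au^4,\qquad ava=v,\qquad(vu)^3=\id .
\]
The resulting linear system does not depend on $\e$. So it suffices to show that a noise that respects these relations is a coboundary. The monomial $x^iy^k$ has \emph{weight} $i-k$, and $a^*$ multiplies it by $2^{i-k}$. After subtracting a coboundary, $Y_a$ has weight $0$.

Since $u^*$ is unipotent, $Y(u^n)=\int_0^n(u^t)^*P\,dt$ for some polynomial $P$. The identity given by $u^na=au^{4n}$ is polynomial in $n$. Differentiating it at $n=0$ gives
\[
a^*P=4P+4x\,\partial_yY_a .
\]
The part of weight $2$ shows that $Y_a$ is constant, and the other parts show that $P$ has weight $2$. So $P=x\,\partial_yf(xy)$ for some polynomial $f$. Subtracting the coboundary of $f(xy)$ makes $Y_u=0$ and keeps $Y_a=0$.

The second relation now gives $Y_v=f_1(xy)$. The third says that $f_1(x(x+y))+f_1(y(x+y))+f_1(-xy)$ is constant. Setting $y=0$ shows that $f_1$ is constant.

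\emph{Shears.} We may now assume that $Y_a,Y_u,Y_v$ are detected. Let $S=S_{d,p}$. The relation $uS=Su$ shows that $Y_S$ is a function of $x$, up to a detected term. The relation $Sa=aS^{2^d}$ then shows that it is a multiple of $x^d$, up to a detected term. The null words $S_{d,p}^{-1}S_{d,p+1}^{1/\e}$ relate these multiples. Hence there are numbers $\kappa_1,\kappa_4$ such that $Y_S-\kappa_d\e^px^d$ is detected for all $p$.

Finally, take the threefold commutator of $S_{4,1}$ with the horizontal translation $v^{-1}S_{1,1}v$. Its germ is that of $S_{1,4}^{\pm24}$. This relation shows that $(\kappa_4+3\kappa_1)-\kappa_1$ is detected. By \eqref{eq:euler}, subtracting the coboundary of $\kappa_1E$ leaves a detected noise on every standard letter. Each step loses only an absolute power of $\e$. \qed

\begin{thebibliography}{DRS}

\bibitem[AI]{AI} M. Asaoka and K. Irie, \emph{A $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces}, Geom. Funct. Anal. 26 (2016).

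\bibitem[BH]{BH} E. Bao and K. Honda, \emph{Definition of cylindrical contact homology in dimension three}, J. Topol. 11 (2018).

\bibitem[BT]{BT} P. Berger and D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. 349 (2019); arXiv:1704.02473.

\bibitem[BFR]{BFR} M. Bessa, C. Ferreira and J. Rocha, \emph{On the stability of the set of hyperbolic closed orbits of a Hamiltonian}, arXiv:0909.3801.

\bibitem[CGH]{CGH} V. Colin, P. Ghiggini and K. Honda, \emph{The equivalence of Heegaard Floer homology and embedded contact homology via open book decompositions I}, Publ. Math. IH\'ES 139 (2024).

\bibitem[CM]{CM} G. Contreras and M. Mazzucchelli, \emph{Proof of the $C^2$-stability conjecture for geodesic flows of closed surfaces}, arXiv:2109.10704.

\bibitem[DRS]{DRS} B. Durand, A. Romashchenko and A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012).

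\bibitem[G]{G} P. G\'acs, \emph{Reliable cellular automata with self-organization}, J. Stat. Phys. 103 (2001).

\bibitem[I]{I} K. Irie, \emph{Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. 9 (2015).

\bibitem[K]{K} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979).

\bibitem[KV]{KV} K. Khodjasteh and L. Viola, \emph{Dynamically error-corrected gates for universal quantum computation}, Phys. Rev. Lett. 102 (2009).

\bibitem[vN]{vN} J. von Neumann, \emph{Theory of Self-Reproducing Automata}, University of Illinois Press, 1966.

\bibitem[N]{N} S. Newhouse, \emph{Quasi-elliptic periodic points in conservative dynamical systems}, Amer. J. Math. 99 (1977).

\bibitem[R]{R} J. Rooney, \emph{Cobordism maps in embedded contact homology}, arXiv preprint, 2019.

\bibitem[RT]{RT} D. Ruelle and F. Takens, \emph{On the nature of turbulence}, Comm. Math. Phys. 20 (1971).

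\bibitem[Sh]{Sh} T. Shibata, \emph{A strictly convex $C^2$ energy hypersurface in $\R^4$ without elliptic Reeb orbits}, arXiv:2612.21436.

\bibitem[Su]{Su} M. Suzuki, \emph{Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations}, Phys. Lett. A 146 (1990).

\bibitem[T]{T} D. Turaev, \emph{Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps}, Nonlinearity 16 (2003).

\bibitem[W]{W} Y. Wang, \emph{Hyperbolic periodic orbits and homoclinic dynamics on contact and Finsler spheres}, arXiv:2612.27827.

\end{thebibliography}

\end{document}
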